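\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sph}{\mathbb S}
\newcommand{\kk}{\Bbbk}
\newcommand{\G}{\mathcal G}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\unit}{\mathbf 1}
\newcommand{\mm}{/\!\!/}

\begin{document}
\title[Nilpotence and periodicity for ring spectra]{Nilpotence and Periodicity Theorems\\ for All Commutative Ring Spectra}
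\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carlson's connectedness theorem says that a splitting of the support of an object comes from an idempotent endomorphism. We show that, for perfect modules over an arbitrary commutative ring spectrum, graded endomorphisms see the whole Balmer spectrum: any two points are separated by a periodic self-map. This carries the periodicity theorem of Hopkins and Smith from the sphere to all commutative ring spectra, with no finiteness hypothesis.

The same argument proves that Balmer's nerves of steel conjecture, which fails for general tensor triangulated categories, holds for every commutative ring spectrum. Both results rest on a nilpotence theorem for rings of positive characteristic in which every homotopy class is nilpotent or invertible.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Supports and endomorphisms}
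The Balmer spectrum of a rigid tensor triangulated category classifies its thick ideals \cite{Bal05}. A basic problem is to decide how much of this space can be read from rings of endomorphisms. Carlson's theorem \cite{Car} gives a first answer: if the support of an object is disconnected, then an idempotent splits the object accordingly. It was extended to tensor triangulated categories by Balmer \cite{Bal07}, and to monoidal triangulated categories by Nakano, Vashaw and Yakimov \cite{NVY}, as an application of their Chinese Remainder Theorem. For stable categories of finite tensor categories, the same authors conjecture that central graded endomorphisms of the unit determine the entire spectrum \cite[Conjecture E]{NVY3}.

In general the unit object does not suffice. The homotopy ring of the sphere spectrum $\Sph$ has one prime over $p$, whereas the Balmer spectrum has infinitely many. The periodicity theorem of Hopkins and Smith \cite{HS} supplies the missing functions, as self-maps of iterated cones. Sanders \cite{San} turned this pattern into a hierarchy of comparison maps for any tensor triangulated category. The existence of enough self-maps has been proved in particular settings, recently for $G$-spectra \cite{BHLM}.

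A second problem concerns the nilpotence of morphisms. It is governed by Balmer's homological spectrum, which surjects onto the Balmer spectrum \cite{Bal20}. The assertion that this surjection is bijective is known as the \emph{nerves of steel conjecture}. Barthel, Hyslop and Ramzi \cite{BHR}, and then Coulembier \cite{Cou}, showed that it fails in general. Hyslop \cite{Hys} proved it for Schur-finite rational categories, which include the perfect modules over rational commutative ring spectra.

We settle both problems for perfect modules over every $\E_\infty$-ring, that is, for every idempotent complete stable symmetric monoidal $\infty$-category generated by its unit.

\subsection{Results in the paper}
Let $R$ be an $\E_\infty$-ring. Write $V(M)\subseteq\Spc\Perf(R)$ for the support of a perfect module $M$, and $\langle M\rangle$ for the thick subcategory it generates. A self-map $v\colon\Sigma^dK\to K$ of a perfect module has a cone $K/v$ and a telescope $v^{-1}K$. We call $v$ \emph{periodic} if $v^{-1}K\otimes K/v=0$. Such a map behaves like a function on $V(K)$, with non-vanishing locus
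\[
D(v):=V(K)\smallsetminus V(K/v).
\]
A \emph{Moore module} is a perfect module whose support is reached from the whole spectrum by finitely many passages from $V(K)$ to $V(K/v)$; see Definition \ref{moore}.

\begin{thmA}
Let $R$ be an $\E_\infty$-ring.
\begin{enumerate}
\item[(a)] For every prime $\bP$ of $\Perf(R)$ and every $M\in\bP$, there is a Moore module $K$ with a periodic self-map $v$ such that $\bP\in D(v)$ and $v^{-1}K\otimes M=0$.
\item[(b)] Any two distinct primes lie in the support of a Moore module having a periodic self-map $v$ such that $D(v)$ contains exactly one of them.
\item[(c)] For every perfect $M$ there are finitely many periodic self-maps $v_i$ of Moore modules $K_i$ such that
$\langle M\rangle=\{N\in\Perf(R): v_i^{-1}K_i\otimes N=0\text{ for all }i\}$.
\end{enumerate}
\end{thmA}

\begin{thmB}
For every $\E_\infty$-ring $R$, the map from the homological spectrum of $\Perf(R)$ to its Balmer spectrum is bijective.
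\end{thmB}

The rational case of Theorem B is Hyslop's. The main work lies at primes of positive residue characteristic. There we show that a spectrum with more than one point forces the existence of a function. The simplest form of this statement is the following. It is false in characteristic zero; see Section \ref{ex0}.

\begin{thmC}
Let $R$ be an $\E_\infty$-ring in which some prime number is nilpotent. If every homogeneous element of $\pi_*R$ is nilpotent or invertible, then every nonzero perfect $R$-module generates $\Perf(R)$.
\end{thmC}

Several ideas in the proofs come from earlier work. The vanishing line argument in Section \ref{sec:split} follows Hopkins and Smith \cite{HS} and, more closely, Randal-Williams's construction of Smith--Toda complexes for graded $\E_2$-algebras over a field \cite[Theorem 5.1]{RW}. The induction in Section \ref{sec:field} imitates the proof that unipotent vector bundles form an abelian category. Killing homotopy classes by maps that detect nilpotence is the method of Mathew \cite{Mat} and of Burklund, Schlank and Yuan \cite{BSY}. Base change of a pullback square along one of its own maps is used by Land and Tamme \cite{LT}. The use of Burklund's quotients \cite{Bur} to model points of a spectrum goes back to \cite{BHR}.

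Our proofs need an amount of commutativity that grows with the number of cells of the modules involved. They do not cover $\E_2$-rings, and they do not settle the conjecture of \cite{NVY3}.

\subsection{Organization of the paper}
Section 2 fixes notation and lists the results we quote. Section 3 proves a nilpotence theorem for cell modules that split over some algebra. Section 4 deduces that a single residue field detects nilpotence, and Section 5 removes the need for a residue field. Theorems A, B and C are proved in Section 6. Section 7 contains examples.

\section{Background on ring spectra and supports}
We use the language of \cite{HA}. Elements of graded groups are always homogeneous, and $X_*=\pi_*X$.

\subsection{Rings, modules and nilpotence}\label{basic}
Modules over an $\E_n$-ring $R$ form an $\E_{n-1}$-monoidal $\infty$-category, whose homotopy category is symmetric monoidal if $n\geq4$. Undecorated tensor products of $R$-modules are taken over $R$. An \emph{$R$-algebra} is an $\E_1$-algebra in $R$-modules. It is a \emph{field} if it is nonzero and all its nonzero homotopy classes are invertible. Modules over a field are free. For $n\geq 2$, inverting homotopy classes preserves $\E_n$-algebras.

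A \emph{class} in a module $M$ is an element $f\in M_*$, viewed as a map from a shift of $R$. For an $R$-algebra $A$, we say that $f$ is \emph{$A$-null} if it vanishes in $(M\otimes A)_*$, and \emph{$A$-nilpotent} if some $f^{\otimes m}$ is $A$-null. A map $R\to R'$ \emph{detects nilpotence} if every $R'$-null class in a perfect module is tensor nilpotent. Such maps are closed under transfinite composition.

\begin{definition}
A ring spectrum $K\neq0$ is \emph{nil-local} if $K_*$ is graded commutative and each of its elements is nilpotent or invertible. It has \emph{residue characteristic $p$} if the prime number $p$ is nilpotent in $K_*$.
\end{definition}

Three elementary facts will be used repeatedly.
\begin{enumerate}
\item[(F1)] Suppose the fiber of $R\to R'$ is a filtered colimit of modules $F$ whose maps to $R$ are tensor nilpotent. Then $R\to R'$ detects nilpotence, since an $R'$-null class in $M$ lifts to some $M\otimes F$. The hypothesis is preserved by base change.
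\item[(F2)] For a pullback of rings, the map $\pi_*(B\times_AC)\to B_*\times_{A_*}C_*$ is surjective with square-zero kernel.
\item[(F3)] If $\kappa$ is a field and $f\otimes g=0$, then $f$ or $g$ is $\kappa$-null. Indeed, a nonzero class in a $\kappa$-module is split injective.
\end{enumerate}

\subsection{The Balmer spectrum and Moore modules}
Let $R$ be an $\E_\infty$-ring. Every thick subcategory of $\Perf(R)$ is an ideal, and $V(M)=\{\bP:M\notin\bP\}$. We have $N\in\langle M\rangle$ if and only if $V(N)\subseteq V(M)$ \cite{Bal05}. For a prime $\bP$, let $L_\bP$ be the finite localization of $R$ away from $\bP$. It is an $\E_\infty$-$R$-algebra, and $\Perf(L_\bP)$ is the idempotent completion of $\Perf(R)/\bP$.

\begin{definition}\label{moore}
A perfect module $K$ is a \emph{Moore module} if there are perfect modules $K_0,\dots,K_r=K$ and periodic self-maps $v_i$ of $K_i$, for $i<r$, such that $V(K_0)=\Spc\Perf(R)$ and $V(K_{i+1})=V(K_i/v_i)$.
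\end{definition}

Moore modules are closed under tensor products: follow a chain for $K$ by the tensor product of $K$ with a chain for $K'$. Integer multiples of periodic maps are periodic, since $K/nv$ is an extension of shifts of $K/v$ and $K/n$.

If $N$ is perfect and $v^{-1}K\otimes N=0$, then $v$ is nilpotent on $K\otimes N$. Hence $D(v)\cap V(N)=\varnothing$.

\subsection{Results from the literature}
\begin{enumerate}
\item[(R1)] A nonzero $p$-local ring spectrum has nonzero $K(h)$-homology for some $0\le h\le\infty$, where $K(\infty)=\F_p$ \cite[Theorem 3]{HS}.
\item[(R2)] Let $m\ge2$, and let $\phi\colon F\to\unit$ be a map in a stably $\E_m$-monoidal $\infty$-category whose cone has a right unital multiplication. Then the cone of $\phi^{\otimes q}$ is an $\E_m$-algebra for $q>m$. This applies when $\phi$ is the square of an even class in an $\E_{m+1}$-ring \cite[Theorems 1.4, 1.5]{Bur}.
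\item[(R3)] Let $0<h<\infty$. Every $T(h)$-local $\E_\infty$-ring maps to the Lubin--Tate theory $E(D)$ of a perfect algebra $D$ of Krull dimension zero, in such a way that base change detects tensor nilpotence of maps of compact $T(h)$-local modules \cite[Theorem 5.1]{BSY}. If $D$ is a field and $\mathfrak m=(p,u_1,\dots,u_{h-1})$, then $E(D)/\mathfrak m$ admits an $E(D)$-algebra structure \cite[\S3]{Ang}, and is a field.
\item[(R4)] The mod $p$ homology of the free $\E_2$-algebra on a sum of spheres is a free graded commutative algebra. Its generators are classes $\xi^k\lambda$ and, for odd $p$, classes $\zeta\xi^k\lambda$, for suitable iterated brackets $\lambda$ of the spheres \cite[III.3]{CLM}. The degrees are given by
\[
|[a,b]|=|a|+|b|+1,\qquad|\xi a|=p|a|+p-1,\qquad|\zeta a|=p|a|+p-2.
\]
Spheres of negative dimension are covered by the Thom isomorphism.
\item[(R5)] The bar construction of the free $\E_2$-algebra on $W$ is the free $\E_1$-algebra on $\Sigma W$ \cite[\S5]{AF}.
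\item[(R6)] There is exactly one homological prime over $\bP$ if and only if the following holds in $\Perf(R)/\bP$: whenever $f\otimes g=0$, there are an object $K\neq0$ and an $m$ with $f^{\otimes m}\otimes K=0$ or $g^{\otimes m}\otimes K=0$ \cite[Theorem A.1]{Bal20}.
\end{enumerate}

\section{A nilpotence theorem for split modules}\label{sec:split}
In this section we lift a split cell module to a universal graded $\E_2$-algebra, and obtain nilpotence from a vanishing line there.

\subsection{Statement of the theorem}
A \emph{cell module} is a module with a finite filtration $0=M_0\to\dots\to M_r=M$ in which each $M_i$ is the cone of a class in $M_{i-1}$. It is \emph{$A$-split} if all these attaching classes are $A$-null.

\begin{theorem}\label{split}
Let $R$ be an $\E_4$-ring, and let $K$ and $A$ be $R$-algebras with $K\otimes A\ne0$. Assume that $K$ is nil-local of residue characteristic $p$. Then every $A$-null class $f$ in an $A$-split cell module $M$ is $K$-nilpotent.
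\end{theorem}

\subsection{Auxiliary lemmas}
Let $\G$ be the $\infty$-category of $\Z^2$-graded spectra with an increasing filtration, under Day convolution. Homotopy groups $\pi_\star$ and spheres $S^\alpha$ in $\G$ are indexed by $\alpha=(j,w,t,u)$. Here $j$ is the homotopical degree, $(w,t)$ is the grading and $u$ is the filtration. We call $w$ the \emph{weight}.

Let $\tau$ be the map that raises filtration by one. The associated graded $\gr X$ and the total colimit $|X|$ are symmetric monoidal functors that preserve colimits. Put $H=\F_p\otimes\unit/\tau$. This is a commutative algebra in $\G$, and $H_\star X=H_*(\gr X;\F_p)$.

\begin{definition}
A \emph{model} is an $\E_2$-algebra $Q$ in $\G$, with an $\E_2$-map $|Q|\to R$, such that $Q$ is built from $\unit$ by attaching finitely many $\E_2$-cells along classes divisible by $\tau$. The degree of each cell must satisfy $j=t-1$, $w\geq1$ and $u\geq0$.
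\end{definition}

Thus $\gr Q$ is the free $\E_2$-algebra on the cells. Also $Q$ vanishes for $u<0$ and for $w<0$, and equals $\unit$ in weight zero. Projection to weight zero makes $\unit$ a $Q$-algebra. A model gives a monoidal functor $\Phi(X)=R\otimes_{|Q|}|X|$ on $Q$-modules. We call it \emph{admissible} if there is a map of $R$-algebras $\Phi(\unit)\to A$.

If $B$ is an algebra over an $\E_2$-algebra, $B\mm e$ denotes the algebra obtained by freely adjoining a nullhomotopy of a map $e$ into $B$.

\begin{lemma}\label{free}
If $F$ is the free $\E_2$-algebra on a graded spectrum $W$, then the $F$-algebra $F\mm W$ is equivalent to $\unit$.
\end{lemma}

\begin{proof}
Give $W$ degree one in an extra grading. The augmentation $F\mm W\to\unit$ is an equivalence in degrees at most one. Base change along $F\to\unit$ turns it into an algebra map from the free $\E_1$-algebra on $\Sigma W$ to $\unit\otimes_F\unit$. This is again an equivalence in degrees at most one, so it is an equivalence by (R5). Finally, this base change is conservative on nonnegatively graded modules.
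\end{proof}

\begin{lemma}\label{model}
For $M$ and $f$ as in Theorem \ref{split}, there are an admissible model $Q$, a cell $Q$-module $\widetilde M$, and a class $\tilde f$ in $\widetilde M$, with $\Phi(\widetilde M,\tilde f)\simeq(M,f)$. The cells of $\widetilde M$ satisfy $j=t$ and $w,u\ge0$, and $\tilde f$ satisfies $j=t-1$.
\end{lemma}

\begin{proof}
We prove the following claim. Let $Q$ be admissible. Let $N$ be a cell $Q$-module whose cells satisfy $j=t$ and have strictly increasing weights, all less than $w$. Let $a$ be an $A$-null class in $\Phi(N)$. Then, after $Q$ is enlarged to another admissible model, $a$ lifts to a class of weight $w$ with $j=t-1$.

The lemma follows by starting with $Q=\unit$, and applying the claim to the attaching classes of $M$ and then to $f$, with $w=1,2,\dots$. Multiplication by $\tau$ makes all filtrations nonnegative.

We use induction on the number of cells of $N$; the case $N=0$ is trivial. After a shift, the first cell of $N$ is $Q$. By induction, the image of $a$ in $\Phi(N/Q)$ lifts to some $b\in\pi_\alpha(N/Q)$. Multiplying $b$ by a power of $\tau$, we may assume that $\alpha$ has $u\ge0$ and that the boundary $y\in\pi_\star Q$ of $b$ is divisible by $\tau$. The class $a$ provides a nullhomotopy of $\Phi(y)$.

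Let $Q'$ be obtained by attaching an $\E_2$-cell of degree $\alpha$ along $y$, and define $|Q'|\to R$ by this nullhomotopy. The tautological nullhomotopy of $y$ in $Q'$ lifts $b$ to a class $\tilde a\in\pi_\alpha(Q'\otimes_QN)$ that realizes to $a$.

It remains to show that $Q'$ is admissible. Put $B=Q'\otimes_Q\unit$, and let $e\in\pi_\alpha B$ be the image of $\tilde a$ under the projection $N\to\unit$ to weight zero. In weights at most $w$, the cofiber of $Q\to Q'$ is $S^\alpha$, as one checks on $\gr$. The same then holds, compatibly, for the cofibers of $N\to Q'\otimes_QN$ and of $\unit\to B$. By construction $\tilde a$ maps to a generator of this sphere. So $e$ is, up to sign, the class of the new cell.

Write $\gr Q$ as the free algebra on $W$. Two applications of Lemma \ref{free} give
\[
\gr(B\mm e)\simeq(\gr Q')\mm(W\oplus S^\alpha)\simeq\unit.
\]
Hence $B\mm e\simeq\unit$ as $Q'$-algebras. The realization of $B$ is the algebra $\Phi(\unit)$ formed over $Q$, which maps to $A$. Under this map, $e$ goes to the image of $a$ under a module map $\Phi(N)\to A$. That image is zero, because $a$ is $A$-null. So the algebra map extends to the realization of $B\mm e$.
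\end{proof}

Fix $\epsilon>0$. For real $\mu$, put $\ell_\mu(j,w,t,u)=j-t+\epsilon u+\mu w$. Let $\G_{\geq c}$ consist of the objects whose homotopy vanishes in degrees with $\ell_\mu<c$. It is generated under colimits and extensions by the spheres it contains, so $\G_{\ge c}\otimes\G_{\ge c'}\subseteq\G_{\ge c+c'}$.

\begin{lemma}\label{selfmap}
Let $X$ be a cell module over a model $Q$, annihilated by a power of $p$. Suppose that $\ell_\mu$ is bounded below on the degrees of $H_\star X$.
\begin{enumerate}
\item[(a)] We have $X\in\G_{\geq-c}$ for some $c$.
\item[(b)] Let $x\in H_\star Q$ satisfy $\ell_\mu(x)=0$, and have even $j$ if $p$ is odd. Then some self-map of $X$ induces multiplication by a power of $x$ on $H_\star X$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The components of $\gr X$ are finite $p$-torsion spectra, so the Hurewicz theorem bounds their connectivity. The component of $X$ in filtration $u$ is a finite extension of components of $\gr X$ in filtrations at most $u$. Since $\epsilon>0$, it satisfies the same bound.

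(b) Consider the $Q$-algebra $E=\End_Q(X)=X\otimes_Q X^\vee$. It is a finite extension of shifts of $X$. So it lies in some $\G_{\ge-c}$ and is annihilated by some $p^a$. We use the multiplicative Adams spectral sequence of the cosimplicial algebra $H^{\otimes(\bullet+1)}\otimes E$.

The difference of the two cofaces of $x$ has the form $\sum a_i\otimes x_i$, with $x_i\in H_\star Q$ and $a_i$ in the augmentation ideal of $H_\star H$. That ideal lies in degrees with $\ell_\mu>0$. So $\ell_\mu(x_i)<0$, and $x_i$ is nilpotent in $H_\star E$. The ring $\pi_\star(H\otimes H\otimes Q)$ is graded commutative of characteristic $p$. Therefore some $x^{p^k}$ defines an element of the zero line of the second page.

This element is central, because $Q$ is an $\E_2$-algebra. By the Leibniz rule, the $p$-th power of a central element is a cycle. Thus, writing $I$ for the fiber of $\unit\to H$, for each $n$ some power of $x$ lifts to $(\unit/I^{\otimes n})\otimes E$. Equivalently, its boundary in $\pi_\star(I\otimes E)$ comes from $\pi_\star(I^{\otimes n}\otimes E)$. This boundary has $\ell_\mu=-1$. So it suffices to find $n$ such that $I^{\otimes n}\otimes E\to I\otimes E$ is zero on homotopy in all degrees with $\ell_\mu<0$.

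Let $Y$ be the truncation of $I/p^a$ to degrees with $\ell_\mu<c$. It has finitely many nonzero homotopy groups, all finite $p$-groups, so it is a finite extension of shifts of $H$. Each map $I^{\otimes(k+1)}\to I^{\otimes k}$ becomes null on tensoring with $H$. Hence $I^{\otimes n}/p^a\to Y$ is null for large $n$, and $I^{\otimes n}/p^a\to I/p^a$ factors through an object of $\G_{\ge c}$. After tensoring with $E$, it factors through $\G_{\geq0}$. Since $E$ is a retract of $E/p^a$, this proves the claim.
\end{proof}

\subsection{Proof of Theorem \ref{split}}
Choose $Q,\widetilde M,\tilde f$ as in Lemma \ref{model}, and choose $\epsilon$ so small that $\ell_\epsilon(\tilde f)<0$. The cells of $\widetilde M$ have $\ell_\epsilon\ge0$.

By (R4), $H_\star Q$ is free graded commutative. It has finitely many generators in each weight, and each of them has $t-j\in\{1,2\}$ and $u\geq0$. For a generator $x$, define $\mu(x)$ by $\ell_{\mu(x)}(x)=0$. Then $\mu(x)\le2/w$, so only finitely many generators have $\mu(x)>\epsilon$. Let $x_1,\dots,x_k$ be the polynomial generators among these, listed with $\mu$ weakly decreasing.

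Choose $a$ with $p^a=0$ in $K_*$, and put $X_0=Q/p^a$. We construct $p$-power torsion cell modules $X_1,\dots,X_k$ such that $K\otimes\Phi(X_i)$ is a nonzero free $K$-module and
\[
H_\star X_i\cong H_\star Q/(x_1^{N_1},\dots,x_i^{N_i})\otimes H_*(\Sph/p^a;\F_p)
\]
for some $N_1,\dots,N_i\geq1$. Suppose $X_{i-1}$ is given, and let $\mu=\mu(x_i)$. The generators with $\ell_\mu<0$ are finite in number, and they act nilpotently on $H_\star X_{i-1}$. So Lemma \ref{selfmap} gives a self-map $v$ of $X_{i-1}$ that induces a power of $x_i$.

The map $v$ has positive weight, while $\unit\otimes_QX_{i-1}$ is concentrated in finitely many weights. So the composite of $v^N$ with $X_{i-1}\to\unit\otimes_QX_{i-1}$ is null for large $N$. Now $K\otimes\Phi(v^N)$ is a matrix over $K_*$. By admissibility its entries vanish in the nonzero ring $(K\otimes A)_*$. They are therefore not units, so they are nilpotent. Increasing $N$, we obtain $K\otimes\Phi(v^N)=0$. Then $X_i=X_{i-1}/v^N$ has the required properties.

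Apply Lemma \ref{selfmap}(a) to $X_k$ with $\mu=\epsilon$. It gives $c$ such that $\widetilde M^{\otimes m}\otimes_Q X_k\in\G_{\ge-c}$ for all $m$. The source of $\tilde f^{\otimes m}\otimes X_k$ is a cell module whose cells have $\ell_\epsilon\le c'+m\,\ell_\epsilon(\tilde f)$, with $c'$ independent of $m$. So this map is null for large $m$. Apply $K\otimes\Phi(-)$. Since $K\otimes\Phi(X_k)$ is free and nonzero, $f^{\otimes m}$ is $K$-null. \qed

\section{Detection of nilpotence by one residue field}\label{sec:field}
In this section we remove the splitting hypothesis when $A$ is a field.

\subsection{Statement of the theorem}
\begin{theorem}\label{field}
Let $R$ be an $\E_4$-ring, and let $K$ and $\kappa$ be $R$-algebras with $K\otimes\kappa\neq0$. Assume that $K$ is nil-local of residue characteristic $p$ and that $\kappa$ is a field. Then every $\kappa$-null class in a perfect module is $K$-nilpotent.
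\end{theorem}

\subsection{Auxiliary lemmas}
A cell module $M$ is $\kappa$-split if and only if the rank of $M\otimes\kappa$ equals the number of cells. So $\kappa$-split modules are closed under duals, tensor products and the subquotients $M_j/M_i$. Call a cell module \emph{pointed} if its first cell is $R$.

\begin{lemma}\label{T}
There is a map of $R$-algebras $T\to\kappa$ with the following properties.
\begin{enumerate}
\item[(a)] As a module under $R$, $T$ is a filtered colimit of pointed $\kappa$-split cell modules.
\item[(b)] Every $\kappa$-split cell module is $T$-split.
\item[(c)] The map $T_*\to(T\otimes\kappa)_*$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
Form the coproduct under $R$ of a set of representatives of all pointed $\kappa$-split modules. Let $T$ be the free $R$-algebra on this module under $R$. For each pointed $\kappa$-split $G$, the unit of $\kappa$ extends to a map $G\to\kappa$. These maps give $T\to\kappa$.

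The algebra $T$ is the filtered colimit of the stages $J_m(G)$ of the James filtration, where $G$ runs over finite coproducts. Here $J_m(G)/J_{m-1}(G)=(G/R)^{\otimes m}$. The composite $G^{\otimes m}\to J_m(G)\to(G/R)^{\otimes m}$ is surjective on $\kappa$-homology. So $J_m(G)$ is $\kappa$-split, which proves (a).

Let $M$ be $\kappa$-split, with cells in degrees $n_i$. Each $M/M_{i-1}$ is a shift of a pointed $\kappa$-split module. So there is a map $\phi_i\colon M/M_{i-1}\to\Sigma^{n_i}T$ that is the unit on the $i$-th cell. By induction on $k$, the maps $\phi_1,\dots,\phi_k$ identify $M_k\otimes T$ with $\bigoplus_{i\le k}\Sigma^{n_i}T$. As they extend to $M$, the map $M_k\otimes T\to M\otimes T$ is split injective. This proves (b).

A $\kappa$-null class $y\in T_*$ lifts to a $\kappa$-null class at some stage of (a). The cone of that class is $\kappa$-split, and hence $T$-split. So $y\otimes1=0$ in $(T\otimes T)_*$, and multiplication gives $y=0$.
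\end{proof}

Call $z\in(X\otimes T)_*$ \emph{invariant} if its two images in $(X\otimes T\otimes T)_*$ agree. Let $S$ be the set of nonzero invariant elements of even degree in $T_*$.

\begin{lemma}\label{inv}
\begin{enumerate}
\item[(a)] The set $S$ is central and multiplicative, and maps to units of $\kappa_*$.
\item[(b)] The set $S$ maps to units of $(K\otimes T)_*$.
\item[(c)] For every map $X\to R$, the image of $(X\otimes T)_*\to T_*$ is zero or meets $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The invariant elements form a subring of $T_*$. If $c$ is invariant and vanishes in $\kappa_*$, then $c\otimes1=1\otimes c=0$ in $(T\otimes\kappa)_*$, so $c=0$. Hence this subring embeds in $\kappa_*$. The left and right actions of $T$ on itself combine to a map $(T\otimes T)\otimes T\to T$. It shows that left and right multiplication by $c\in S$ are homotopic maps of $R$-modules.

(b) Let $c\in S$, and let $X$ be the cone of right multiplication by $c$. It is a left $T$-module, so there is an algebra map $T\to A:=\End_R(X)$. By (a), left multiplication by $c$ on $X$ vanishes after precomposition with $T\to X$, and after postcomposition with the boundary map. Its square is therefore zero. So $c^2$ vanishes in $A_*$, and $c^2\otimes1=1\otimes c^2=0$ in $(T\otimes A)_*$.

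Thus $c^2$ lifts to an $A$-null class at some stage of Lemma \ref{T}(a). That stage is $T$-split, and hence $A$-split. If $K\otimes A\ne0$, Theorem \ref{split} shows that $c$ is nilpotent in $(K\otimes T)_*$. This is impossible, as $c$ is a unit in the nonzero ring $(K\otimes\kappa)_*$. So $K\otimes A=0$, and hence $K\otimes X=0$.

(c) Let $C$ be the cone of $X\to R$. The image in question is the right ideal $J=\ker(T_*\to(C\otimes T)_*)$. Let $0\neq d\in J$. Lift $d$ to a class $d'$ at a stage $G$ of Lemma \ref{T}(a), such that $d'$ vanishes in $C\otimes G$. Then $d'\otimes1\in(G\otimes T)_*$ is nonzero, is invariant, and vanishes in $C\otimes G\otimes T$.

Choose the least $i$ such that $d'\otimes1$ comes from a class $z\in(G_i\otimes T)_*$. Since $G_i\otimes T\to G\otimes T$ is split injective, $z$ has the same three properties. Projecting $z$ to the $i$-th cell gives a nonzero invariant element $c\in J$. Then $c^2\in S\cap J$.
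\end{proof}

\subsection{Proof of Theorem \ref{field}}
Let $T'$ be the Ore localization of the $\E_1$-ring $T$ at $S$ \cite[\S7.2.3]{HA}. The map $T\to\kappa$ factors through $T'$. Put $X'=(X\otimes T)\otimes_TT'$, so that $X'_*=S^{-1}(X\otimes T)_*$.

Suppose that $X'$ is a retract of a free $T'$-module, and let $h\colon X\to R$ be any map. By Lemma \ref{inv}(c), $h'$ is zero or surjective on homotopy groups. So $h'$ is null or split surjective. In both cases its fiber is a retract of a free module. Every cell module is obtained from $0$ by repeatedly taking fibers of maps to shifts of $R$. Consequently $X'$ is a retract of a free module for every perfect $X$, and the dichotomy applies to every map $X\to R$ with $X$ perfect.

Let $f\colon R\to M$ be $\kappa$-null, with $M$ perfect, and let $h\colon X\to R$ be its fiber. Then $h$ is surjective on $\kappa$-homology, so $h'$ is not null. Thus $h'$ is split surjective and $f'=0$. By Lemma \ref{inv}(b), $f$ vanishes in $M\otimes K\otimes T$. Hence it vanishes in $M\otimes K\otimes G$ for some pointed $\kappa$-split $G$.

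Let $\phi\colon F\to R$ be the fiber of $R\to G$. Its dual is a $\kappa$-null class in the $\kappa$-split module $F^\vee$. So $K\otimes\phi^{\otimes m}=0$ for some $m$, by Theorem \ref{split}. The image of $f$ in $M\otimes K$ lifts to $M\otimes K\otimes F$. Therefore $f^{\otimes m}$ is $K$-null. \qed

\section{Nil-local algebras have one point}
In this section we treat nil-local algebras that need not map to any field. A pullback construction produces rings that do, at the cost of one degree of commutativity each time it is used.

\subsection{Statement of the theorem}
\begin{theorem}\label{local}
Let $R$ be an $\E_\infty$-ring, and let $f$ and $g$ be classes in perfect modules with $f\otimes g=0$. There is an integer $n$ with the following property. If $K$ is a nil-local $\E_n$-$R$-algebra of positive residue characteristic, then $f$ or $g$ is $K$-nilpotent.
\end{theorem}

\subsection{Auxiliary lemmas}
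For an algebraically closed field $\Omega$ of characteristic $p$, let $\kk=\Omega^{tS^1}$. This is an $\E_\infty$-$\F_p$-algebra with $\kk_*=\Omega[\beta^{\pm1}]$ and $|\beta|=2$.

\begin{definition}
A \emph{$\kk$-point} is a nonzero $\E_n$-ring $A$, with an $\E_n$-map $\kk\to A$, such that for every $a\in A_*$ some power $a^{p^k}$ lies in $\kk_*$.
\end{definition}

Here $n\geq3$. Every $\kk$-point is nil-local.

\begin{lemma}\label{point}
Let $K$ be an $\E_n$-ring with $n\geq5$ and $K\otimes_\Sph\F_p\ne0$. For a suitable $\Omega$, there is an $\E_{n-2}$-map from $K$ to a $\kk$-point.
\end{lemma}

\begin{proof}
Let $D$ be the localization of $\pi_*(K\otimes_\Sph\F_p)$ at a minimal homogeneous prime. Choose a maximal family of even elements $z_i\in D$ that are algebraically independent over $\F_p$ modulo nilpotents. Then $D$ contains the graded fraction field $F$ of $\F_p[z_i]$, and its even elements are integral over $F$. Let $\Omega$ be an algebraic closure of a rational function field $\F_p(t_i)$. Embed $F$ in $\kk_*$ by $z_i\mapsto\lambda_i:=t_i\beta^{|z_i|/2}$.

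The corresponding localization $A_1$ of $K\otimes_\Sph\kk$ has homotopy ring $D\otimes_{\F_p}\kk_*$, which is flat over $\kk_*[z_i]$. So any powers of the elements $z_i-\lambda_i$ form a regular sequence. By (R2), each $A_1/(z_i-\lambda_i)^{2n}$ is an $\E_{n-1}$-algebra over $A_1$. Their tensor product $A_2$ over $A_1$ is an $\E_{n-2}$-algebra.

The ring $\pi_*A_2$ surjects, with nil kernel, onto $D\otimes_F\kk_*\neq0$. So its even elements are integral over $\kk_*$. Let $A$ be the localization of $A_2$ at a minimal homogeneous prime. Since $\Omega$ is algebraically closed, every even element of $A_*$ is the sum of an element of $\kk_*$ and a nilpotent. Odd elements square to even ones, and to zero if $p$ is odd. Thus $A$ is a $\kk$-point.
\end{proof}

The next lemma is the key step.

\begin{lemma}\label{pinch}
Let $B\to A$ be a map of $\E_n$-rings, where $n\geq4$, $B$ is nil-local and $A$ is a $\kk$-point. It has a factorization $B\to B'\to A$ by maps of $\E_{n-1}$-rings such that:
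\begin{enumerate}
\item[(a)] $B'$ is a $\kk$-point;
\item[(b)] $B\to B'$ detects nilpotence;
\item[(c)] the map from the fiber of $B\to A$ to the fiber of $B'\to A$ is zero on homotopy groups.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
P=B\times_A\kk,\qquad B'=B\otimes_P\kk,\qquad\Gamma=\kk\otimes_P\kk.
\]
The relative tensor products are $\E_{n-1}$-rings, and $B'$ maps to $A\otimes_AA=A$.

(a) Tensoring the pullback square with $\kk$ over $P$ gives
\[
\kk\simeq B'\times_{A\otimes_P\kk}\Gamma.
\]
Since $A$ is a free $\kk$-module, the graded commutative $\F_p$-algebra $\pi_*(A\otimes_P\kk)$ is spanned by products $a\gamma$ with $a\in A_*$ and $\gamma\in\Gamma_*$. So each of its elements has a $p^k$-th power in the image of $\Gamma_*$. By (F2), each element of $B'_*$ then has a $p^k$-th power in the image of $\kk_*$. Finally, $B'\neq0$ because it maps to $A$.

(b) We first show that $P$ is nil-local. If an element of $P_*$ is nonzero in $\kk_*$, it is a unit in $A_*$. It is then a unit in $B_*$, and so in $P_*$. If it vanishes in $\kk_*$, it is not a unit in $B_*$. It is then nilpotent in $B_*$, and so in $P_*$ by (F2). In particular $p$ is nilpotent in $P_*$.

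Write the fiber of $P\to\kk$ as a filtered colimit of perfect modules $F$. The dual of each map $F\to P$ is $\kk$-null. So these maps are tensor nilpotent, by Theorem \ref{field} with $R=K=P$. Now apply (F1) to the base change $B\to B'$.

(c) The fiber of $B\to A$ is the fiber of $P\to\kk$. By naturality, its map to the fiber of $B\otimes_P\kk\to A$ factors through the fiber of $P\otimes_P\kk\to\kk$, which is zero.
\end{proof}

\begin{lemma}\label{iterate}
Let $B\to A$ be as in Lemma \ref{pinch}. Let $M$ be a retract of a cell $B$-module with $r\le n-3$ cells. Then every $A$-null class in $M$ is tensor nilpotent.
\end{lemma}

\begin{proof}
Apply Lemma \ref{pinch} $r$ times to obtain $B=B_0\to\dots\to B_r\to A$. Let $I_i$ be the fiber of $B_i\to A$. An $A$-null class is a map from a shift of $M^\vee$ to $B$ that lifts to $I_0$. The map $I_0\to I_r$ is a composite of $r$ module maps that vanish on homotopy groups. By induction on cells, it annihilates every map from a cell module with $r$ cells. So the class is $B_r$-null, and $B\to B_r$ detects nilpotence.
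\end{proof}

\subsection{Proof of Theorem \ref{local}}
Suppose the targets of $f$ and $g$ are retracts of cell modules with $a$ and $b$ cells. Take $n=ab+8$, and let $p$ be the residue characteristic of $K$.

\emph{Case 1: $K\otimes_\Sph\F_p\neq0$.} Lemmas \ref{point} and \ref{pinch} give an $\E_{n-3}$-map $K\to A$ to a $\kk$-point that detects nilpotence. It suffices to show that $f$ or $g$ is $A$-nilpotent.

The $\E_{n-4}$-ring $B=A\otimes_\kk A$ is again a $\kk$-point, and multiplication is an $\E_{n-4}$-map $B\to A$. For perfect $A$-modules $X$ and $Y$, let $X\boxtimes Y$ be the tensor product of their base changes along the two maps $A\to B$. The external product
\[
X_*\otimes_{\kk_*}Y_*\to(X\boxtimes Y)_*
\]
is bijective for $X=Y=A$, and hence always.

Regard $f$ and $g$ as classes over $A$. The class $f\boxtimes g$ is $A$-null, because $f\otimes g=0$. By Lemma \ref{iterate}, $f^{\otimes m}\boxtimes g^{\otimes m}=0$ for some $m$. Since $\kk_*$ is a graded field, one of the two factors is zero.

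\emph{Case 2: $K\otimes_\Sph\F_p=0$.} By (R1), $K(h)_*K\ne0$ for some $0<h<\infty$. Choose a map $R\to L_{T(h)}R\to E(D)$ as in (R3), and a finite spectrum $Z$ of type $h$. Write the unit of $K$ as a filtered colimit of maps $\eta_i\colon R\to K_i$ with $K_i$ perfect.

Suppose $Z\otimes_\Sph E(D)\otimes_RK=0$. Then some $Z\otimes_\Sph\eta_i$ becomes null over $E(D)$, so it is $T(h)$-locally tensor nilpotent. Multiplying in $K$, we find that $Z^{\otimes m}\otimes_\Sph R\to Z^{\otimes m}\otimes_\Sph K$ is zero on $K(h)$-homology for some $m$. This contradicts the K\"unneth formula.

The ideal $\mathfrak m$ acts nilpotently on $Z\otimes_\Sph E(D)$, so it follows that $E(D)/\mathfrak m\otimes_RK\neq0$. This module remains nonzero after localization at some maximal ideal of $D$. As $D$ is reduced of dimension zero, the local ring there is a perfect field $D'$. Thus $\kappa=E(D')/\mathfrak m$ is a field over $R$ with $\kappa\otimes K\ne0$. Now (F3) and Theorem \ref{field} finish the proof. \qed

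\section{A general version of the periodicity theorem}
In this section we construct a nil-local algebra at each prime, and deduce the results of the introduction.

\subsection{Statement of the theorem}
\begin{theorem}\label{main}
Let $R$ be an $\E_\infty$-ring, let $\bP$ be a prime of $\Perf(R)$, and let $f$ and $g$ be classes in perfect modules with $f\otimes g=0$. There are a Moore module $K$, a periodic self-map $v$ of $K$ with $\bP\in D(v)$, and an integer $m$, such that
\[
f^{\otimes m}\otimes v^m=0\qquad\text{or}\qquad g^{\otimes m}\otimes v^m=0.
\]
\end{theorem}

Throughout the proof we write $L=L_\bP$.

\subsection{Proof in positive residue characteristic}
Assume that $R/p\notin\bP$ for some prime number $p$. Let $n$ be given by Theorem \ref{local}.

For a perfect module $X$, let $\phi_X\colon F_X\to R$ be the fiber of the unit $R\to X\otimes X^\vee$. By (R2), the cone $K_X$ of $\phi_X^{\otimes(n+1)}$ is an $\E_n$-$R$-algebra. It lies in $\langle X\rangle$, and $X$ is a retract of $X\otimes K_X$ because $X\otimes\phi_X=0$. So $V(K_X)=V(X)$.

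Let $C$ be the tensor product of the algebras $K_X$, as $X$ runs over representatives of the Moore modules not in $\bP$. It is the filtered colimit of the finite tensor products $K_\sigma$. Each $K_\sigma$ is a Moore module, and $K_\sigma\notin\bP$ because $\bP$ is prime. So $L\otimes C\neq0$. Also $p$ is nilpotent in $C_*$, since $R/p$ is one of the modules $X$.

Let $c\in C_*$ be even and invariant, that is, $c\otimes1=1\otimes c$ in $(C\otimes C)_*$. We claim that $c$ is nilpotent or becomes a unit in $L\otimes C$. It comes from an invariant element of some $K_\sigma$, and invariance gives $c^{-1}K_\sigma\otimes K_\sigma/c=0$. Thus $c$ is a periodic self-map of $K_\sigma$, and $X=K_\sigma/c$ is a Moore module. If $X\in\bP$, then $c$ is a unit in $L\otimes K_\sigma$. Otherwise $K_X$ is a tensor factor of $C$. In that case $c^{-1}K_\sigma\otimes K_X=0$ shows that $c$ is nilpotent in $C_*$. This proves the claim.

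Now form the $\E_n$-$R$-algebra
\[
C^\dagger=C\times_{C\otimes C}C.
\]
If $a\otimes1=1\otimes b$, then multiplication gives $a=b$. So by (F2), $C^\dagger_*$ surjects onto the invariant elements of $C_*$ with square-zero kernel. Let $S\subseteq C^\dagger_*$ be the set of elements that become units in $L\otimes C$. The claim, applied to squares, shows that every element outside $S$ is nilpotent. Hence $S^{-1}C^\dagger$ is nil-local of residue characteristic $p$.

By Theorem \ref{local}, one of the two classes, say $f$, is $S^{-1}C^\dagger$-nilpotent. So the image of some $f^{\otimes m}$ over $C^\dagger$ is annihilated by an even element of $S$. For large $\sigma$, the image of this element in $C_*$ comes from an invariant $v\in\pi_*K_\sigma$ that is a unit in $L\otimes K_\sigma$ and annihilates $f^{\otimes m}$ over $K_\sigma$. Multiplication by $v$ on $K=K_\sigma$ has the required properties. \qed

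\subsection{Proof in residue characteristic zero}
We need a lemma whose argument is due to Mathew \cite[\S4]{Mat}. For $y$ of odd degree, the free rational $\E_\infty$-ring on $y$ is the exterior algebra $\Lambda[y]$. The fiber of $\Lambda[y]\to\Q$ is a shift of $\Q$, so its map to $\Lambda[y]$ has tensor square zero. By (F1), every base change of $\Lambda[y]\to\Q$ detects nilpotence.

\begin{lemma}\label{rational}
Let $B\neq0$ be a rational $\E_\infty$-ring in which every nonzero even class is invertible. Then there is an $\E_\infty$-map from $B$ to a field that detects nilpotence.
\end{lemma}

\begin{proof}
For a nonzero odd class $y$, put $B'=B\otimes_{\Lambda[y]}\Q$. The map $B\to B'$ detects nilpotence, so $B'\neq0$. Resolve $\Q$ by $\Lambda[y]\otimes\Q[z]$ with $dz=y$. Differentiation in $z$ gives a fiber sequence of $B$-modules
\[
B\to B'\xrightarrow{\ \partial\ }\Sigma^{|z|}B'.
\]
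Here $\partial$ is locally nilpotent on $B'_*$, and the boundary of $1$ is $\pm y$.

Suppose an even class $a$ satisfies $\partial a\neq0$ and $\partial^2a=0$. Then $\partial a$ comes from a unit of $B_*$. So $1$ lies in the image of $\partial$, and $y=0$, a contradiction. Thus $\partial$ vanishes on even classes, and $B\to B'$ is bijective in even degrees. Iterating transfinitely kills all odd classes.
\end{proof}

Now assume that $R/p\in\bP$ for all $p$, so that $L$ is rational. A \emph{Koszul algebra} is an $\E_\infty$-ring obtained from $R_\Q$ by finitely many steps $K\mapsto K/x=K\otimes_{\Q[x]}\Q$, with $x$ even. It is compact both as an algebra and as a module over $R_\Q$.

For a Koszul algebra $K$, the multiplication $K\otimes_RK\to K$ is a finite composite of base changes of maps $\Lambda[y]\to\Q$. To see this inductively, let $K'=K/x$, and factor its multiplication as
\[
K'\otimes_RK'\to K'\otimes_KK'\to K'.
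\]
The first map is a base change of $K\otimes_RK\to K$, and the second of $\Q\otimes_{\Q[x]}\Q\to\Q$. It follows that $v\otimes1-1\otimes v$ is nilpotent for every even $v\in K_*$. So $v$ is a periodic self-map of $K$ over $R_\Q$.

Starting from $C=R_\Q$, repeatedly replace $C$ by $C/x$, for even classes $x$ that are not units in $L\otimes C$. This preserves the condition $L\otimes C\neq0$, as do filtered colimits. By the small object argument we reach a filtered colimit $C$ of Koszul algebras such that $L\otimes C\neq0$ and every nonzero even class of $C$ is a unit in $L\otimes C$.

Invert these classes, and apply Lemma \ref{rational} and (F3). One of the two classes, say $f$, becomes nilpotent. By compactness, there are a Koszul algebra $K$ with $L\otimes K\neq0$ and an even class $v\in K_*$ that is a unit in $L\otimes K$, such that $f^{\otimes m}\otimes v=0$.

It remains to descend from $R_\Q$ to $R$. Let $X$ be a perfect $R$-module. A nonzero multiple of a periodic self-map of $X_\Q$ lifts to a self-map $w$ of $X$. Some power of $w\otimes1$ on $X\otimes X/w$ is then annihilated by an integer $N\geq1$. So $Nw\otimes1$ is nilpotent on $X\otimes X/w$ and on $X\otimes X/N$, which shows that $Nw$ is periodic.

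By induction, $K$ is the rationalization of a Moore module, and a nonzero multiple of $v$ lifts to a periodic self-map of it. After multiplying this map by a further integer, the equation $f^{\otimes m}\otimes v=0$ holds over $R$. Since $L$ is rational, $\bP\in D(v)$. This completes the proof of Theorem \ref{main}. \qed

\subsection{Proofs of Theorems A, B and C}
For a perfect module $M$, let $f_M\colon R\to M\otimes M^\vee$ be the unit, and let $g_M$ be the dual of its fiber $\phi_M$. The map $f_M\otimes g_M$ is adjoint to $f_M\circ\phi_M$, so it is zero. Also $f_M\otimes M$ is split injective.

\begin{proof}[Proof of Theorem A]
(a) Apply Theorem \ref{main} to $f_M$ and $g_M$. In $\Perf(R)/\bP$, both $g_M$ and $v$ are invertible and $K\neq0$. So the first alternative holds, and $f_M^{\otimes m}\otimes v^m=0$. Tensoring with $M$ gives $v^m\otimes M=0$.

(b) Let $\bP\neq\bQ$. We may assume that there is $M\in\bP\smallsetminus\bQ$. Choose $K$ and $v$ as in (a), so that $\bP\in D(v)$ and $\bQ\notin D(v)$. If $\bQ\in V(K)$, we are done. Otherwise take a chain for $K$ as in Definition \ref{moore}, and the largest $i$ with $\bQ\in V(K_i)$. Then $\bQ\in D(v_i)$, while $\bP\in V(K_i/v_i)\subseteq V(K_i)$.

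(c) By (a), the complement of $V(M)$ is covered by constructible sets $D(v)$ with $v^{-1}K\otimes M=0$. It is compact in the constructible topology, so finitely many sets $D(v_i)$ cover it. Their telescopes annihilate $\langle M\rangle$. Conversely, if they annihilate a perfect module $N$, then $V(N)$ misses every $D(v_i)$. So $V(N)\subseteq V(M)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
We check (R6). By duality we may assume that $f$ and $g$ are classes. Apply Theorem \ref{main} to the ring $L_\bP$ and the zero prime. We obtain $K\neq0$ and an invertible self-map $v$, so $f^{\otimes m}\otimes K=0$ or $g^{\otimes m}\otimes K=0$. The object $K\oplus\Sigma K$ lies in $\Perf(R)/\bP$ and has the same property.
\end{proof}

\begin{proof}[Proof of Theorem C]
If $M\neq0$, then $f_M$ is not tensor nilpotent. By Theorem \ref{local} with $K=R$, some $\phi_M^{\otimes m}$ is zero. So $R$ is a retract of its cone, which lies in $\langle M\rangle$.
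\end{proof}

\section{Examples}
We illustrate the results with the sphere and with a rational ring.

\subsection{The sphere spectrum}
Let $R=\Sph_{(p)}$ and $0<h<\infty$. Let $\bP$ consist of the finite $K(h)$-acyclic spectra, and let $M$ have type $h+1$. Theorem A(a) gives a finite spectrum with nonzero $K(h)$-homology and a self-map that is invertible on $K(h)$-homology and nilpotent on $K(h')$-homology for $h'>h$. Tensoring with a spectrum of type $h$ gives a $v_h$-self-map in the sense of \cite{HS}. Like the original proof, this one depends on the nilpotence theorem, here through (R1) and (R3).

\subsection{Failure of Theorem C in characteristic zero}\label{ex0}
Consider the commutative differential graded algebra
\[
R=\Q[x,y]/(y^2)\otimes\Lambda[\theta],\qquad|x|=|y|=0,\quad|\theta|=-1,\qquad dx=y\theta,\quad dy=d\theta=0.
\]
Then $R_0=\Q\oplus y\,\Q[x]$ and $R_{-1}=\theta\,\Q[x]$ on homotopy groups, so $R$ is nil-local. On the Koszul algebra $K=R\otimes\Lambda[\gamma]$, with $d\gamma=y$, the element $v=x-\gamma\theta$ is a cycle.

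Base change along the map $R\to\Q[x]$ that kills $y$ and $\theta$. It takes $K/v$ to a nonzero complex supported at $x=0$. So $K/v$ generates a proper nonzero thick subcategory. The function $x$, which is invisible on the unit, appears as a periodic self-map of a Moore module, as Theorem A predicts. In characteristic $p$, the power $x^p$ is already a cycle in $R$.

\end{document}
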